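\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\def\g{\mathfrak{g}}\def\p{\mathfrak{p}}\def\k{\mathfrak{k}}
\def\aa{\mathfrak{a}}\def\bb{\mathfrak{b}}\def\uu{\mathfrak{u}}
\def\rr{\mathfrak{r}}\def\zz{\mathfrak{z}}
\def\HH{\mathcal{H}}\def\PP{\mathcal{P}}\def\QQ{\mathcal{Q}}\def\EE{\mathcal{E}}
\def\ad{\mathrm{ad}}\def\Exp{\mathrm{Exp}}\def\Ind{\mathrm{Ind}}
\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}\def\Op{\mathrm{Op}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{The Plancherel formula and the exponential map\\ for general symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

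\begin{abstract}
Nous obtenons la formule de Plancherel des espaces symétriques d'un groupe algébrique réel quelconque, en la ramenant à celle d'espaces symétriques réductifs attachés aux points de $\p^*$. Dans la carte exponentielle, corrigée par la racine carrée du jacobien, cette réduction est exactement une transformation de Fourier partielle. Dans le cas résoluble, l'isomorphisme de Rouvière se prolonge en un calcul fonctionnel borélien.
\medskip

We obtain the Plancherel formula for the symmetric spaces of an arbitrary real algebraic group, by reducing it to that of reductive symmetric spaces attached to the points of $\p^*$. In the exponential chart, corrected by the square root of the Jacobian, this reduction is exactly a partial Fourier transform. In the solvable case, Rouvière's isomorphism extends to a Borel functional calculus.
\end{abstract}

\section*{Introduction}

Let $G/K$ be a symmetric space, with $\g=\k\oplus\p$, and let $J$ be the Jacobian of its exponential map. For solvable spaces Rouvière \cite{Ro86} proved that $\Exp$, corrected by $J^{1/2}$, is compatible with the convolution of invariant germs of distributions. Torossian \cite{To02} obtained the same result for very symmetric spaces by means of Kontsevich's graphs. These theorems are the local part of what one would like to have for every symmetric space. One wants an orbit method which decomposes $L^2(G/K)$ along the $K$-orbits of $\p^*$, and which the corrected exponential map turns into Fourier analysis on $\p$. As the last remark of \cite{To02} recalls, semisimple spaces forbid a statement of this simplicity.
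\medskip

In this article we show that, for the $L^2$ theory, they are the only obstacle.
\medskip

Let $G$ be any real linear algebraic group, or a covering of one. We partition $\p^*$ canonically into affine subspaces, indexed by a set $\PP$. Each $q\in\PP$ carries a subgroup $B_q$, an oscillator representation $\rho_q$, and a \emph{reductive} symmetric space with a flat line bundle. If $\HH_q$ is the $L^2$ space of this bundle, we prove that
\[
L^2(G/K)\simeq\int^{\oplus}_{\PP/K}\Ind_{B_q}^G(\HH_q\otimes\rho_q)\,d\dot q ,
\]
and we determine all intertwining operators, hence the multiplicities (Theorem~\ref{plancherel}). For algebraic $G$ the spaces $\HH_q$ are decomposed by the theorem of Delorme \cite{De98} and van den Ban--Schlichtkrull \cite{BS05}, so this gives the Plancherel formula of $G/K$.

We then compute the kernel of \emph{every} bounded invariant operator on $L^2(G/K)$ in exponential coordinates. After multiplication by $J^{1/2}$, it is obtained from the kernels of the reductive pieces by a partial Fourier transform, with no correction factor (Theorem~\ref{descent}). This is a formula of Kirillov type for wave packets of spherical distributions. The same computation gives the action of the invariant differential operators on the spectrum (Theorem~\ref{diffop}). We also show that the spherical distribution vectors of any irreducible unitary representation of an algebraic group form a finite-dimensional space (Theorem~\ref{vectors}). Finally we drop algebraicity, and for simply connected solvable symmetric spaces we extend Rouvière's isomorphism from invariant polynomials to all bounded invariant functions on $\p^*$ (Theorem~\ref{solvable}).
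\medskip

Outside the reductive case, the Plancherel formula was known for nilpotent spaces (Benoist \cite{Be84a}), for exponential solvable spaces (Benoist \cite{Be84b}, Lipsman \cite{Li89}), for several families of semi-direct products (Lipsman \cite{Li86,Li93}), and for group manifolds (Duflo \cite{Du82}). To our knowledge the general case is new. The induction scheme is Mackey's, in the form that Duflo gave it for algebraic groups, and a single step of it appears in the papers of Lipsman. The cancellation of Jacobians is modelled on the proofs of Kirillov's character formula, see \cite{Kh82}. The closest algebraic result is Torossian's generalized Harish-Chandra homomorphism \cite{To93}; see also \cite{CT08,Ro14}.

\section{Recollections}

\subsection{Recollections on symmetric spaces}

\subsubsection{The groups}

By an \emph{algebraic} group we mean an open subgroup of the real points of a linear algebraic group. A \emph{locally algebraic} group is a second countable Lie group given with a surjective morphism onto an algebraic group, with discrete central kernel. The actions on linear forms and subspaces that we use are semi-algebraic actions of this quotient. Their orbits are therefore locally closed and admit semi-algebraic cross-sections, and their stabilizers are locally algebraic. We write $G(x)$ for the stabilizer of $x$.

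A unipotent subgroup is a subgroup $\exp\uu$, where the subalgebra $\uu$ consists of nilpotent matrices. It is closed and simply connected. A locally algebraic group is the semi-direct product of a Levi factor and of its unipotent radical. The Levi factor can be chosen stable under a given algebraic involution \cite{Mo56}.

Until Section~\ref{nonalg}, $G$ is locally algebraic, $\sigma$ is an involution of $G$ covering an algebraic involution, and $K$ is an open subgroup of $G^\sigma$. We write $M^\pm$ for the eigenspaces of $\sigma$ in a space $M$, so that $\k=\g^+$ and $\p=\g^-$. We identify $\p^*$ with $\k^\perp\subset\g^*$. If $U$ is unipotent and $\sigma$-stable, then $U\cap K=\exp\uu^+$; we denote this group by $U^+$.

\subsubsection{Marked pairs}

A \emph{marked pair} is a quadruple $(G,K,A,\ell)$. Here $A$ is a normal, $\sigma$-stable, unipotent subgroup, and $\ell\in\aa^*$ is $G$-invariant and vanishes on $\aa^+$. Its representation is the unitarily induced representation
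\[
\HH=\Ind_{KA}^G(1\otimes e^{i\ell}).
\]
It consists of the square integrable functions on $G$ such that
\[
\phi(gka)=|{\det}_{\p/\aa^-}k|^{1/2}\,e^{-i\ell(\log a)}\,\phi(g).
\]
For $A=1$ this is $L^2(G/K)$, realized on half-densities.

We use two facts from \cite{Po72}. The smooth vectors of an induced representation are smooth functions on the group, with values in the smooth vectors of the inducing representation, and evaluation is continuous. A dense invariant subspace of smooth vectors is dense in the space of all smooth vectors.

\subsubsection{Kernels in the exponential chart}

Let $\p_0$ be the set of $Y\in\p$ such that every eigenvalue $x$ of $\ad Y$ satisfies $|\mathrm{Im}\,x|<\pi$. It is open, star-shaped, $K$-stable, and stable under translation by the $(-1)$-eigenspace of the unipotent radical. Put $S(x)=\sinh x/x$. Let $Y\in\p_0$, and let $M$ be a subquotient of $\g$ or $\g^*$ which is stable under $\sigma$ and $Y$. We set
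\[
d_M(Y)=\big({\det}_M S(Y)\big)^{1/2}.
\]
Since $Y$ exchanges $M^+$ and $M^-$, the restrictions of $Y^2$ to these spaces have the same non-zero eigenvalues. Hence
\begin{equation}\label{dM}
d_M(Y)={\det}_{M^+}S(Y)={\det}_{M^-}S(Y)>0,\qquad \mathrm{tr}_M\,Y=0 .
\end{equation}
The function $d_M$ is multiplicative in exact sequences and is unchanged by duality.

For a marked pair, $\Exp:Y\mapsto\exp(Y)KA$ is a local diffeomorphism from $\p_0/\aa^-$ to $G/KA$, with Jacobian $J=d_{\g/\aa}$. A \emph{test function} is a smooth function $\varphi$ on $\p_0$, compactly supported modulo $\aa^-$, such that $\varphi(Y+Z)=e^{-i\ell(Z)}\varphi(Y)$ for $Z\in\aa^-$. Let $\EE\varphi\in\HH$ be its push-forward by $\Exp$ as a half-density. If $\Exp$ is injective near the support of $\varphi$, then $\EE\varphi$ vanishes outside the image of this support, and near the support
\[
(\EE\varphi)(\exp Y)=J(Y)^{-1/2}\varphi(Y).
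\]
The general case follows by a partition of unity.

Let $T$ be a bounded operator commuting with $G$. Then $T\EE\varphi$ is a smooth vector, and we define
\begin{equation}\label{kappa}
\langle\kappa_T,\varphi\rangle=(T\EE\varphi)(1).
\end{equation}
For $A=1$, $\kappa_T$ is a $K$-invariant distribution on $\p_0$. It is the Schwartz kernel of $T$, read in exponential coordinates and multiplied by $J^{1/2}$.

Let $\p^*[\ell]=\{f\in\p^*: f|_\aa=\ell\}$. On this affine space put
\[
\widehat\varphi(f)=\int_{\p/\aa^-}\varphi(Y)e^{if(Y)}dY .
\]
Lebesgue measures on dual spaces are always normalized so that Fourier inversion holds with no constant. Formula (\ref{kappa}) also applies to an invariant differential operator $D$, and then
\[
\langle\kappa_D,\varphi\rangle=\int_{\p^*[\ell]}P\,\widehat\varphi
\]
for a $K$-invariant polynomial $P$, the \emph{symbol} of $D$. The map $P\mapsto D$ is bijective. For $A=1$ it is Rouvière's map, that is, symmetrization corrected by $J^{1/2}$.

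All these definitions make sense as well when the trivial character of $K$ is replaced by a character of finite order.

\subsection{Recollections on Mackey theory}

No involution is involved in this section. The references are \cite{Ma58} and \cite{Du82}.

\subsubsection{Characters of a normal subgroup}\label{mackey}

Let $A$ be a normal unipotent subgroup of $G$. Let $\Sigma$ be a Borel set of characters of $\aa$, pairwise non-conjugate under $G$, equipped with a measure. Let $\Pi_\ell$ be a measurable field of unitary representations of the groups $G(\ell)$, such that $A$ acts in $\Pi_\ell$ by $e^{i\ell}$. Then the operators commuting with $\int^\oplus_\Sigma\Ind_{G(\ell)}^G\Pi_\ell$ are exactly the operators $\int^\oplus_\Sigma\Ind\,T_\ell$, where $T_\ell$ is a bounded measurable field commuting with $\Pi_\ell$. Every irreducible unitary representation of $G$ which is trivial on $[A,A]$ is induced from an irreducible $\Pi_\ell$.

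\subsubsection{Heisenberg groups}\label{heis}

Let $B$ be locally algebraic with unipotent radical $U$. Let $A\subset U$ be a unipotent subgroup, normal in $B$, and let $\ell\in\aa^*$ be $B$-invariant. We call $(B,A,\ell)$ \emph{terminal} if $[\uu,\uu]\subset\aa$ and $\ell([\cdot,\cdot])$ is non-degenerate on $V=\uu/\aa$. The case $V=0$ is allowed.

In that case $U/A$ acts simply transitively on the extensions $v\in\uu^*$ of $\ell$. So a Levi factor $R$ of $B(v)$ is a Levi factor of $B$. It is unique modulo $\exp\ker\ell$, because $A$ becomes central in this quotient. Let $f_v\in\bb^*$ be the form which is equal to $v$ on $\uu$ and to $0$ on $\rr$. Let $\widetilde R$ be the pull-back to $R$ of the metaplectic covering of $Sp(V)$. Let $\rho$ be the oscillator representation of $\widetilde R\ltimes U$ in which $A$ acts by $e^{i\ell}$.

The unitary representations of $B$ in which $A$ acts by $e^{i\ell}$ are the $\tau\otimes\rho$, where $\tau$ is a genuine representation of $\widetilde R$. The commutant of $\tau\otimes\rho$ is that of $\tau$.

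\subsubsection{The chain attached to a linear form}\label{chain}

Let $f\in\g^*$. Start from $G_0=G$ and $\aa_0=0$. Suppose that $G_j$ and its normal unipotent subgroup $A_j$ are constructed, and that $\ell_j=f|_{\aa_j}$ is $G_j$-invariant. Let $\uu$ be the Lie algebra of the unipotent radical of $G_j$, and put
\begin{gather*}
\zz_1=\{X\in\uu:[X,\uu]\subset\ker\ell_j\},\qquad \zz_2=\{X\in\uu:[X,\uu]\subset\zz_1\},\\
\aa_{j+1}=\{X\in\zz_2:[X,\zz_2]\subset\ker\ell_j\},\qquad G_{j+1}=G_j(f|_{\aa_{j+1}}).
\end{gather*}
Then $\aa_{j+1}$ is $G_j$-stable, it contains $\aa_j$, and $[\aa_{j+1},\aa_{j+1}]\subset\ker\ell_j$.

We stop when $\aa_{j+1}=\aa_j$. The triple $(G_j,A_j,\ell_j)$ is then terminal. Indeed $\zz_1=\aa_j$, and $\zz_2/\aa_j$ is symplectic. So $\uu=\zz_2+\mathfrak c$, where $\mathfrak c$ is the centralizer of $\zz_2$ modulo $\ker\ell_j$. The ideal $\mathfrak c/\aa_j$ of the nilpotent algebra $\uu/\aa_j$ meets its centre $\zz_2/\aa_j$ trivially. It is therefore zero, and $\uu=\zz_2$.

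The \emph{parameter} of $f$ is the pair $q=(\uu,v)$, where $\uu$ belongs to the last step and $v=f|_\uu$. It determines the whole chain, since all the $\aa_j$ lie in $\uu$. We write $B_q$, $U_q$, $R_q$, $\rho_q$, $f_q$ for the objects of Section~\ref{heis} attached to the terminal triple and to $v$. The construction is semi-algebraic in $f$, and $G$ acts on the set $\QQ$ of all parameters.

For a genuine representation $\tau$ of $\widetilde R_q$ put
\[
\pi(q,\tau)=\Ind_{B_q}^G(\tau\otimes\rho_q).
\]
Apply Sections~\ref{mackey} and \ref{heis} along the chain. We get the following form of Duflo's classification. The irreducible unitary representations of $G$ are the $\pi(q,\tau)$ with $\tau$ irreducible, the pair $(q,\tau)$ being unique up to conjugacy. Moreover, for a direct integral over pairwise non-conjugate parameters,
\begin{equation}\label{commutant}
\End_G\int^\oplus\pi(q,\tau_q)\simeq\int^\oplus\End_{\widetilde R_q}(\tau_q).
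\end{equation}

\subsection{Recollections on the Weyl calculus}\label{weyl}

Keep the notation of Section~\ref{heis}. Divide by $\ker\ell$, and identify $V$ with the kernel of $v$ in $\uu$. For $X\in\bb$ put
\[
h_X(w)=(\exp w\cdot f_v)(X)\qquad(w\in V).
\]
This is a polynomial of degree at most $2$, homogeneous quadratic if $X\in\rr$. We have $\rho(X)=i\,\Op(h_X)$, where $\Op$ is Weyl quantization.

We use Mehler's formula \cite{Ho95}. If the eigenvalues $x$ of $Y\in\mathfrak{sp}(V)$ satisfy $|\mathrm{Im}\,x|<\pi$, then the Weyl symbol of $\rho(\exp Y)$ is
\begin{equation}\label{mehler}
\big({\det}_V\cosh(Y/2)\big)^{-1/2}\exp\big(i\,h_{2\tanh(Y/2)}\big).
\end{equation}

\section{Descent methods for symmetric spaces}

\subsection{The partition of $\p^*$}\label{partition}

Let $f\in\p^*$. Since $\sigma f=-f$, all the groups of its chain are $\sigma$-stable, and each $(G_j,K\cap G_j,A_j,\ell_j)$ is a marked pair. Let $\PP\subset\QQ$ be the set of parameters of elements of $\p^*$. The affine spaces
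\[
L_q=\{f\in\p^*:f|_{\uu}=v\},\qquad q=(\uu,v)\in\PP,
\]
form a $K$-invariant partition of $\p^*$.

For $q\in\PP$ we choose $R_q$ stable under $\sigma$, and we put $K_q=K\cap R_q$. The reductive symmetric space attached to $q$ is $X_q=R_q/K_q$. Its tangent space is $\rr^-\simeq\bb^-/\uu^-$.

The involution $\sigma$ reverses the symplectic form of $V$. So $V^+$ and $V^-$ are complementary Lagrangian subspaces, stable under $K_q$. We realize $\rho_q$ in $\Ind_{U^+A}^U(1\otimes e^{i\ell})=L^2(V^-)$. The inverse image $\widetilde K_q$ of $K_q$ in $\widetilde R_q$ then acts by
\begin{equation}\label{epsilon}
(\rho_q(k)F)(n)=\varepsilon_q(k)\,|{\det}_{V^-}k|^{-1/2}F(k^{-1}nk),
\end{equation}
where $\varepsilon_q$ is a genuine character and $\varepsilon_q^4=1$. We define
\[
\HH_q=\Ind_{\widetilde K_q}^{\widetilde R_q}\varepsilon_q^{-1}.
\]

For $\varphi\in C_c^\infty(\p_0)$ we define a test function on $\rr^-$ by
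\begin{equation}\label{phiq}
\varphi_q(Y)=\int_{\uu^-}\varphi(Y+Z)\,e^{if_q(Y+Z)}\,dZ .
\end{equation}
Here $Y$ may be replaced by any of its lifts to $\bb^-$.

The symbol $\int_\PP dq$ denotes the following iterated integral. We integrate over the forms $\ell_1$ on $\aa_1$ which vanish on $\aa_1^+$. For each $\ell_1$ we integrate over its extensions $\ell_2$ to $\aa_2$ which vanish on $\aa_2^+$, and so on, and finally over the extensions $v$. Each of these affine spaces carries the Lebesgue measure dual to the corresponding factor of $dZ$ in (\ref{phiq}). By Fubini's theorem, $dq$ is the quotient of the Lebesgue measure of $\p^*$ by the Lebesgue measures of the $L_q$.

\begin{lem}\label{finite}
Let $x$ be a point of $\PP$, or a linear form on a $G$-stable and $\sigma$-stable subspace of $\g$ with $\sigma x=-x$. The fixed points of $\theta=-\sigma$ in the orbit $Gx$ form a closed submanifold. It is a finite union of $K$-orbits, each of which is open in it.
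\end{lem}

\pf We have $\theta(gx)=\sigma(g)x$, so $\theta$ is a smooth involution of $Gx$. At a fixed point $y$ the tangent space of the fixed submanifold is $\k y$. Hence the $K$-orbits are open in this submanifold. Being semi-algebraic, it has finitely many components.\fin

\subsection{First reduction}

Let $(G,K,A_0,\ell_0)$ be a marked pair, with representation $\HH$. Let $A\supset A_0$ be a normal, $\sigma$-stable, unipotent subgroup such that $[\aa,\aa]\subset\ker\ell_0$. Put
\[
\Lambda=\{\ell\in\aa^*:\ \ell|_{\aa_0}=\ell_0,\ \ell|_{\aa^+}=0\}.
\]
This is an affine space with direction $\vec\Lambda=(\aa^-/\aa_0^-)^*$. For $\ell\in\Lambda$, the quadruple $(G(\ell),K(\ell),A,\ell)$ is a marked pair. We denote its representation by $\HH_\ell$.

We call $\ell$ \emph{regular} if $\dim\k\ell$ and $\dim\p\ell$ are both maximal. The regular points form a non-empty Zariski open subset of $\Lambda$. The next lemma is the reason why $J^{1/2}$ is the right correction.

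\begin{lem}\label{jacobian}
Let $\ell$ be regular. Then $K(\ell)$ acts on $\vec\Lambda/\k\ell$ through a finite group, and
\[
d_{\aa/\aa_0}(Y)=d_{\g/\g(\ell)}(Y)\qquad\text{for all }Y\in\p_0\cap\g(\ell).
\]
\end{lem}

\pf Near $\ell$, the spaces $\p\cap\g(\ell')$ with $\ell'\in\Lambda$ form a vector bundle. Extend $Y$ to a local section $Y(\ell')$ and differentiate the identity $Y(\ell')\ell'=0$. This gives $Y\vec\Lambda\subset\p\ell$. In the same way $\k(\ell)\vec\Lambda\subset\k\ell$. The first assertion follows, since $K(\ell)$ acts through an algebraic group.

The space $(\aa/\aa_0)^*$ contains $\g\ell\simeq\g/\g(\ell)$. The element $Y$ exchanges the two eigenspaces of $\sigma$ in the quotient, and it kills one of them, namely the image of $\vec\Lambda$. So $Y^2=0$ on the quotient, which contributes $1$ to $d$.\fin

For $\phi\in\HH$ smooth and compactly supported, and for a test function $\varphi$, put
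\begin{align*}
\phi^\ell(g)&=\int_{\aa^-/\aa_0^-}\phi(g\exp Z)\,e^{i\ell(Z)}dZ&&(g\in G),\\
\phi_\ell(b)&=|{\det}_{\g/\g(\ell)}b|^{-1/2}\,\phi^\ell(b)&&(b\in G(\ell)),\\
\varphi_\ell(Y)&=\int_{\aa^-/\aa_0^-}\varphi(Y+Z)\,e^{i\ell(Z)}dZ&&(Y\in\p_0\cap\g(\ell)).
\end{align*}

\begin{prop}\label{step}
(a) The map $\phi\mapsto(\phi^\ell)$ defines a unitary isomorphism
\[
\HH\simeq\int^\oplus_{\Lambda/K}\Ind_{G(\ell)}^G\HH_\ell .
\]
For regular $\ell$, the value at $1$ of the component of $\phi$ is $\phi_\ell\in\HH_\ell$.

(b) Let $\phi=\EE\varphi$ and let $\ell$ be regular. Then $\phi_\ell=\EE\varphi_\ell$. Moreover $\phi^{\ell'}(g)=0$ whenever $\ell'\in\Lambda\setminus K\ell$ and $g\ell'=\ell$.

(c) An operator $T\in\End_G\HH$ is given, for almost every $\ell$, by a finite matrix of $G(\ell)$-intertwining operators, indexed by the $K$-orbits in $G\ell\cap\Lambda$. Let $T_\ell\in\End_{G(\ell)}\HH_\ell$ be the diagonal entry at $K\ell$. Then
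\[
\langle\kappa_T,\varphi\rangle=\int_\Lambda\langle\kappa_{T_\ell},\varphi_\ell\rangle\,d\ell ,
\]
and the integral converges absolutely.
\end{prop}

\pf (a) The quotient $KA/KA_0$ is the vector space $\aa^-/\aa_0^-$. A change of variable gives
\[
\phi^\ell(gka)=|{\det}_{\p/\aa^-}k|^{1/2}\,|{\det}_{\vec\Lambda}k|^{1/2}\,e^{-i\ell(\log a)}\,\phi^{k\ell}(g).
\]
By the Euclidean Plancherel theorem and induction in stages, $\HH$ is induced from the representation of $KA$ on the half-densities of $\Lambda$. In this representation $K$ acts geometrically and $A$ acts by multiplication by $e^{i\ell}$. Disintegrating along the $K$-orbits, we get the direct integral of the representations
\[
\Ind_{K(\ell)A}^G(1\otimes e^{i\ell})=\Ind_{G(\ell)}^G\HH_\ell .
\]
For regular $\ell$ and $k\in K(\ell)$, Lemma~\ref{jacobian} gives $|\det_{\vec\Lambda}k|=|\det_{\k/\k(\ell)}k|$. So $\phi^\ell$ has the covariance required of an element of this induced representation. The factor in the definition of $\phi_\ell$ is the usual one for induction in stages.

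(b) Suppose that $\phi^{\ell'}(g)\neq0$ and $g\ell'=\ell$. Then $g=\exp(Y)ka$ with $Y\in\p_0$, $k\in K$ and $a\in A$. So $\ell=e^{Y}\ell''$, where $\ell''=k\ell'\in\Lambda$. Applying $-\sigma$ gives $\ell=e^{-Y}\ell''$, and therefore $e^{2Y}\ell=\ell$. The function $(e^{2x}-1)/x$ does not vanish for $|\mathrm{Im}\,x|<\pi$. Hence $Y\ell=0$ and $k\ell'=\ell$. This proves the second assertion. Taking $\ell'=\ell$, it also shows that the points of $G(\ell)$ where $\phi_\ell\neq0$ are of the form $\exp(Y)ka$, with $k\in K(\ell)$ and $Y\in\g(\ell)$ in the support of $\varphi$ modulo $\aa^-$.

Using a partition of unity on $\p/\aa^-$, we may assume that the exponential map of $G/KA$ is injective near the projection of the support of $\varphi$. Take $Y\in\g(\ell)$ above this neighbourhood, and $Z\in\aa^-$. Modulo $\exp\ker\ell_0$ the group $A$ is abelian, and
\[
\exp(Y+Z)=\exp(Y)\exp\Big(\frac{1-e^{-\ad Y}}{\ad Y}Z\Big)\in\exp(Y)\exp\big(S(Y)Z\big)A^+ .
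\]
We have $\ell(S(Y)Z)=\ell(Z)$, because $Y\ell=0$. We also have $J(Y+Z)=J(Y)$. Make the change of variable $Z\mapsto S(Y)Z$ in the definition of $\phi^\ell$. By (\ref{dM}), $\exp Y$ has determinant $1$ on $\g/\g(\ell)$, and
\[
\phi_\ell(\exp Y)=d_{\aa/\aa_0}(Y)\;d_{\g/\aa_0}(Y)^{-1/2}\,\varphi_\ell(Y).
\]
Now
\[
d_{\g/\aa_0}=d_{\g/\g(\ell)}\;d_{\g(\ell)/\aa}\;d_{\aa/\aa_0}.
\]
By Lemma~\ref{jacobian} the first and the last factor are equal at $Y$. So $\phi_\ell(\exp Y)=d_{\g(\ell)/\aa}(Y)^{-1/2}\varphi_\ell(Y)$, as claimed.

(c) By Lemma~\ref{finite}, the map from $\Lambda/K$ to the set of $G$-orbits has finite fibres. Regroup the direct integral in (a) along these fibres and apply Section~\ref{mackey}. This gives the description of $T$.

Let $\phi=\EE\varphi$ and $\psi=T\phi$. Consider the component of $\phi$ over $G\ell$. Its value at $1$ is the family of the restrictions of the functions $\phi^{\ell'}$ to the cosets $\{g:g\ell'=\ell\}$, one for each $K$-orbit. By (b), the only non-zero member of this family is $\phi_\ell=\EE\varphi_\ell$. An induced operator acts on the values of smooth vectors. So for almost every $\ell$
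\[
\psi_\ell=T_\ell\,\EE\varphi_\ell,\qquad\text{hence}\qquad\psi^\ell(1)=\langle\kappa_{T_\ell},\varphi_\ell\rangle .
\]

The function $\ell\mapsto\psi^\ell(1)$ is almost everywhere equal to the Fourier transform of $Z\mapsto\psi(\exp Z)$. For a G{\aa}rding vector this follows from Fubini's theorem, and $\psi$ is a finite sum of G{\aa}rding vectors \cite{DM78}. Since $\psi$ is smooth, all the derivatives of $Z\mapsto\psi(\exp Z)$ are square integrable. So its Fourier transform is integrable, and the integral is $\psi(1)$.\fin

\subsection{Second reduction}

Now let $(B,K,A,\ell)$ be a terminal marked pair, with representation $\HH$. The extensions of $\ell$ to $\uu$ which vanish on $\uu^+$ form an affine space $\Lambda'$. The group $U^+$ acts transitively on it, and $V^+$ simply transitively. Fix $v\in\Lambda'$. We use the notation of Sections~\ref{weyl} and \ref{partition} for $q=(\uu,v)$, and we drop the index $q$ from $R$, $\rho$ and $\varepsilon$. We have $K=K_q\ltimes U^+$.

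Let $\eta$ be the Dirac mass at the origin of $V^-$. It is a $U^+$-invariant distribution vector of $\rho$, and $\langle F,\eta\rangle=F(1)$.

\begin{lem}\label{gauss}
Let $Y\in\mathfrak{sp}(V)$ exchange $V^+$ and $V^-$, and suppose that its eigenvalues $x$ satisfy $|\mathrm{Im}\,x|<\pi$. Then, as distributions in $Z\in V^-$,
\[
\langle\rho(\exp(Y+Z))\eta,\eta\rangle=d_V(Y)^{-1/2}\int_{V^+}e^{ih_{Y+Z}(w)}\,dw .
\]
\end{lem}

\pf After pairing with a test function in $Z$, both sides are continuous in $Y$. So we may assume that $Y$ is invertible. Then $Y+Z$ is conjugate under $\exp V^+$ to the sum of $Y$ and a central element. Such a conjugation changes neither side, and the central element multiplies both sides by the same scalar. So we may assume that $Z=0$.

The formula for the kernel of a Weyl operator gives $\langle\Op(F)\eta,\eta\rangle=\int_{V^+}F$. We apply it to the symbol (\ref{mehler}). The result is a Fresnel integral with a non-degenerate phase. Put
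\[
C=\big(\tanh(Y/2)/(Y/2)\big)^{1/2}.
\]
This is an even function of $Y$, holomorphic in the strip. So $C$ preserves $V^+$, and $h_{2\tanh(Y/2)}(w)=h_Y(Cw)$. The change of variable $w\mapsto Cw$ leaves the factor
\[
{\det}_{V^+}\big(\cosh(Y/2)\,C\big)^{-1}=\big({\det}_{V^+}S(Y)\big)^{-1/2}=d_V(Y)^{-1/2}.
\]
\fin

For $\phi\in\HH$ and $r\in\widetilde R$, let $F_r\in L^2(V^-)$ be the function $n\mapsto\phi(rn)$ on $U$, and put
\[
\Phi(r)=\rho(r)F_r .
\]
For a test function $\varphi$ and $v'\in\Lambda'$, define $\varphi_{v'}$ on $\bb^-/\uu^-$ by formula (\ref{phiq}), with the form $f_{v'}$ and with the integral taken over $\uu^-/\aa^-$.

\begin{prop}\label{last}
(a) The map $\phi\mapsto\Phi$ is a unitary isomorphism $\HH\simeq\HH_q\otimes\rho$.

(b) If $\phi=\EE\varphi$, then the section $r\mapsto\langle\Phi(r),\eta\rangle$ of $\HH_q$ is $\EE\varphi'$, where $\varphi'=\int_{\Lambda'}\varphi_{v'}\,dv'$.

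(c) If $T=T_q\otimes1$, then
\[
\langle\kappa_T,\varphi\rangle=\int_{\Lambda'}\langle\kappa_{T_q},\varphi_{v'}\rangle\,dv' ,
\]
and the integral converges absolutely.
\end{prop}

\pf (a) By (\ref{epsilon}) we have $\Phi(rk)=\varepsilon(k)\,|\det_{\rr^-}k|^{1/2}\,\Phi(r)$ for $k\in\widetilde K_q$. Left translation of $\phi$ by $n\in U$ replaces $\Phi$ with $\rho(n)\Phi$. Left translation by $r_0\in\widetilde R$ replaces it with $\rho(r_0)\Phi(r_0^{-1}\,\cdot\,)$. The map is unitary by Fubini's theorem.

(b) Using a partition of unity on $\rr^-$, we may assume that the exponential map of $X_q$ is injective near the projection of the support of $\varphi$. Both sections vanish outside the image of this projection. Let $Y\in\rr^-$ lie in it. For any function $F\in C_c^\infty(V^-)$ we have $F=\int_{V^-}F(\exp Z)\rho(\exp Z)\eta\,dZ$. Hence
\[
\langle\Phi(\exp Y),\eta\rangle=\int_{V^-}\phi(\exp Y\exp Z)\,\langle\rho(\exp Y\exp Z)\eta,\eta\rangle\,dZ .
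\]
The function $g\mapsto\phi(g)\rho(g)\eta$ is right invariant under $U^+A$, and $\exp(Y+Z)$ lies in $\exp(Y)\exp(S(Y)Z)\,U^+A$. We substitute $S(Y)Z$ for $Z$ and use $J=d_\rr\,d_V$. By Lemma~\ref{gauss},
\begin{align*}
\langle\Phi(\exp Y),\eta\rangle
&=d_\rr(Y)^{-1/2}\,d_V(Y)^{1/2}\int_{V^-}\varphi(Y+Z)\,\langle\rho(\exp(Y+Z))\eta,\eta\rangle\,dZ\\
&=d_\rr(Y)^{-1/2}\int_{V^+}\int_{V^-}\varphi(Y+Z)\,e^{ih_{Y+Z}(w)}\,dZ\,dw .
\end{align*}
For $v'=\exp w\cdot v$ we have $f_{v'}=\exp w\cdot f_v$. So the inner integral is $\varphi_{v'}(Y)$, which proves (b).

(c) The operator $T_q\otimes 1$ commutes with pairing against $\eta$. So $(T\phi)(1)=(T_q\,\EE\varphi')(1)$ by (b). The function $v'\mapsto\varphi_{v'}$ is rapidly decreasing, together with all its derivatives in $Y$, and its values are supported in a fixed compact set. We may therefore exchange $\kappa_{T_q}$ with the integral.\fin

Changing $v$ to $v'$ conjugates all the data by an element of $U^+$, and this element acts trivially on $\bb/\uu$. So in (c) we may replace $\kappa_{T_q}$ by the kernel attached to $v'$.

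\subsection{The Plancherel formula}

Give $\PP/K$ the measure class $d\dot q$ which is the image of the Lebesgue measure of $\p^*$. By Lemma~\ref{finite}, the map $\PP/K\to\QQ/G$ has finite fibres. We remove from $\PP$ a $K$-stable null set, so that the conditional measures on these fibres charge every remaining point.

Let $q\in\PP$, and let $q_1,\dots,q_n$ represent the $K$-orbits in $Gq\cap\PP$. Choose $g_i\in G$ with $g_iq_i=q$. Then $g_i$ carries $\HH_{q_i}$ to a genuine representation of $\widetilde R_q$, and we put
\[
\HH_q^{\mathrm{tot}}=\bigoplus_{i=1}^n g_i\cdot\HH_{q_i}.
\]

\begin{theo}\label{plancherel}
Let $G/K$ be a symmetric space of a locally algebraic group. Then
\[
L^2(G/K)\simeq\int^\oplus_{\PP/K}\Ind_{B_q}^G(\HH_q\otimes\rho_q)\,d\dot q .
\]
The commutant of $G$ is the direct integral of the algebras $\End_{\widetilde R_q}\HH_q^{\mathrm{tot}}$ over the $G$-conjugacy classes which meet $\PP$. In particular, write
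\[
\HH_q^{\mathrm{tot}}\simeq\int^\oplus m_q(\tau)\,\tau\,d\mu_q(\tau)
\]
for the decomposition into irreducible representations. Then the decomposition of $L^2(G/K)$ into pairwise inequivalent irreducible representations is
\[
L^2(G/K)\simeq\int^\oplus_{G\PP/G}\int^\oplus m_q(\tau)\,\pi(q,\tau)\,d\mu_q(\tau)\,d\dot q .
\]
\end{theo}

\pf Start from the marked pair $(G,K,1,0)$. Apply Proposition~\ref{step}(a) with $A_1$. Then, for each regular $\ell_1$, apply it to $(G_1,K\cap G_1,A_1,\ell_1)$ with $A_2$, and continue in this way. The groups depend semi-algebraically on $\ell_1,\ell_2,\dots$, so the fields of representations are Borel. The discarded points form a null set by Fubini's theorem. After at most $\dim\g$ steps the pair is terminal, and we apply Proposition~\ref{last}(a).

A $K$-orbit in $\PP$ is the same thing as a $K$-orbit of forms $\ell_1$, together with a $K(\ell_1)$-orbit of forms $\ell_2$, and so on. The last choice, that of $v$, contributes a single orbit. So induction in stages gives the first formula.

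Now regroup this direct integral along the fibres of $\PP/K\to\QQ/G$. We obtain the direct integral of the $\pi(q,\HH_q^{\mathrm{tot}})$ over pairwise non-conjugate parameters. The remaining assertions follow from (\ref{commutant}).\fin

Suppose that $G$ is algebraic, or a finite covering of an algebraic group. Then the identity component of $\widetilde R_q$ is in Harish-Chandra's class. The restriction of $\HH_q$ to it is a finite sum of direct summands of $L^2$ spaces of reductive symmetric spaces. These are decomposed explicitly in \cite{De98,BS05}. One passes to $\widetilde R_q$ by Clifford theory for its finite group of components.

By Theorem~\ref{plancherel}, an operator $T\in\End_GL^2(G/K)$ is a field of finite matrices. We denote by $T_q\in\End_{\widetilde R_q}\HH_q$ the diagonal entry at $Kq$. Every bounded measurable $K$-equivariant field $(T_q)$ arises in this way.

\begin{theo}\label{descent}
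Let $T$ be any bounded $G$-invariant operator on $L^2(G/K)$. For every $\varphi\in C_c^\infty(\p_0)$ we have
\[
\langle\kappa_T,\varphi\rangle=\int_{\PP}\Big\langle\kappa_{T_q},\ \int_{\uu_q^-}\varphi(\,\cdot+Z)\,e^{if_q(\,\cdot\,+Z)}\,dZ\Big\rangle\,dq .
\]
Here $\kappa_{T_q}$ is the kernel of $T_q$ on the reductive space $X_q$. Each of the successive integrals in $dq$ converges absolutely, for almost all values of the outer variables.
\end{theo}

\pf Apply Proposition~\ref{step}(c) along the chain, and then Proposition~\ref{last}(c). A diagonal entry of a diagonal entry is a diagonal entry, so the operator obtained at the end is $T_q$. The successive transforms $\varphi\mapsto\varphi_{\ell_1}\mapsto\varphi_{\ell_2}\mapsto\cdots$ compose to (\ref{phiq}), by Fubini's theorem.\fin

\noindent{\bf Conclusion:} For $T=1$, Theorem~\ref{descent} is Fourier inversion on $\p$. Take for $T$ the multiplication by a bounded function of $\pi(q,\tau)$. The left side is then a wave packet of spherical distributions of $G/K$, integrated against the Plancherel measure. The right side expresses it through the wave packets of the spaces $X_q$ and the quotient of Lebesgue measure on $\p^*$. So the theorem fixes the normalization of the Plancherel measure and gives the spherical distributions on $\Exp\,\p_0$.

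\subsection{Application to invariant differential operators}

\begin{lem}\label{invariant}
Let $F$ be a $K$-invariant Borel function on $\p^*$, of polynomial growth. For $q\in\PP$ there is a $K_q$-invariant function $F_q$ on $(\bb^-/\uu^-)^*$ such that
\[
F(f)=F_q(f|_{\bb}-f_q)\qquad(f\in L_q).
\]
Moreover
\[
\int_{\p^*}F\,\widehat\varphi=\int_\PP\Big(\int F_q\,\widehat{\varphi_q}\Big)dq .
\]
\end{lem}

\pf Consider one step of the chain, and let $f\in\p^*[\ell]$. For $Z\in\aa^+$ we have $\exp Z\cdot f=f+Z\cdot f$. The forms $Z\cdot f$ fill the annihilator of $\g(\ell)$ in $\p^*$. So the fibres of the restriction map from $\p^*[\ell]$ to $\g(\ell)^*$ are $A^+$-orbits, and $F$ descends to a $K(\ell)$-invariant function $F_\ell$. Integrating $\widehat\varphi$ along these fibres gives $\widehat{\varphi_\ell}$. We iterate this and use Fubini's theorem.\fin

\begin{theo}\label{diffop}
Let $D$ be an invariant differential operator on the half-densities of $G/K$, with symbol $P\in S(\p)^K$. Consider the transform of Theorem~\ref{plancherel} on smooth compactly supported half-densities. For almost every $q$, it carries $D$ to the operator induced by $D_q\otimes1$, where $D_q$ is the invariant differential operator on $X_q$ with symbol $P_q$.

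In particular, if Rouvière's map is multiplicative for almost every $X_q$, then it is multiplicative for $G/K$.
\end{theo}

\pf We first treat the situation of Proposition~\ref{step}. Let $\ell$ be regular, and let $D_\ell$ be the operator with symbol $P_\ell$. Let $\phi$ be smooth and compactly supported. Near the fibre of $G/KA_0\to G/KA$ over the origin, it is of the form $\EE\varphi$. By the proof of Lemma~\ref{invariant} and by Proposition~\ref{step}(b),
\[
(D\phi)(1)=\int_\Lambda\langle\kappa_{D_\ell},\varphi_\ell\rangle\,d\ell=\int_\Lambda(D_\ell\phi_\ell)(1)\,d\ell .
\]
Translating $\phi$ by $a\in A$ multiplies $\phi_\ell$ by $e^{i\ell(\log a)}$. By uniqueness of the Fourier transform and by continuity, $(D\phi)_\ell(1)=(D_\ell\phi_\ell)(1)$ for all regular $\ell$. Translating by $G$ gives $(D\phi)^\ell=(\Ind\,D_\ell)\,\phi^\ell$.

In the situation of Proposition~\ref{last}, the $U^+$-invariance of $P$ shows that $P_q$ does not depend on $v'\in\Lambda'$. So $(D\phi)(1)=\langle\kappa_{D_q},\varphi'\rangle$. By Proposition~\ref{last}(b), this is the value at $1$ of $(D_q\otimes1)\phi$. Both operators commute with $B$, so they are equal.

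The first assertion follows by iteration. Every smooth compactly supported section on $X_q$ is obtained from some $\phi$ by these steps. Hence $(DD')_q=D_qD'_q$. Under the hypothesis of the second assertion, the symbol of $DD'$ is therefore $PP'$ on almost every $L_q$, and hence everywhere.\fin

If $G$ is solvable, then $\rr$ is abelian, and we recover Rouvière's isomorphism. In general, the failure of his formula is measured along each $L_q$ by its failure on $X_q$, where the Harish-Chandra homomorphism computes it.

\subsection{Application to spherical distribution vectors}

The first reduction also applies to representations which are not generic. The following theorem extends van den Ban's finiteness theorem \cite{Ba87} to all algebraic groups.

\begin{theo}\label{vectors}
Let $\pi=\pi(q,\tau)$ be any irreducible unitary representation of $G$. Let $\chi$ be a character of $K$, not necessarily unitary, which is trivial on the unipotent subgroups of $K$. Let $q_1,\dots,q_n$ represent all the $K$-orbits in $Gq\cap\PP$, with no null set removed, and write $\pi=\pi(q_i,\tau_i)$. Then there is an injection
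\[
\Hom_K(\pi^\infty,\chi)\hookrightarrow\bigoplus_{i=1}^n\Hom_{\widetilde K_{q_i}}(\tau_i^\infty,\chi_i),
\]
where $\chi_i$ is the product of $\chi\,\varepsilon_{q_i}^{-1}$ and a positive character.

In particular the left side is zero if $Gq$ does not meet $\PP$. It is finite-dimensional if $G$ is a finite covering of an algebraic group.
\end{theo}

\pf In the situation of Proposition~\ref{step}, let $\pi=\Ind_{G(\ell)}^G\pi_1$, where $\ell$ is any extension of $\ell_0$ to $\aa$. The compactly supported smooth sections over $G\ell$ with values in $\pi_1^\infty$ are dense in $\pi^\infty$. So an element $\xi$ of $\Hom_K(\pi^\infty,\chi)$ is determined by the vector-valued distribution that it defines on $G\ell$.

An element $Z\in\aa^+$ acts on sections by multiplication by the function $\ell'\mapsto i\ell'(Z)$. So these functions annihilate $\xi$. Their common zero set is the submanifold $G\ell\cap\Lambda$ of Lemma~\ref{finite}. At a point $\ell'$ of it, the normal space is $\p\ell'$, and this space injects into $(\aa^+)^*$. The functions therefore generate the ideal of the submanifold. It follows that $\xi$ is a distribution on $G\ell\cap\Lambda$, with no transverse derivatives.

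Apply Frobenius reciprocity for equivariant distributions \cite{Br56} on each of the finitely many orbits $K\ell'$. Then $\xi$ is determined by one functional for each orbit, on the smooth vectors of the corresponding conjugate of $\pi_1$. This functional is equivariant under $K(\ell')$ for $\chi$ times a product of powers of absolute values of determinants. The new character is again trivial on unipotent subgroups, so we can iterate.

In the terminal case, $\tau^\infty\otimes\rho^\infty$ is dense in the smooth vectors of $\tau\otimes\rho$. The $U^+$-invariant continuous functionals on $\rho^\infty=\mathcal S(V^-)$ are the multiples of $\eta$. So $\xi$ is the tensor product of a functional on $\tau^\infty$ with $\eta$, and (\ref{epsilon}) gives its character.

For a finite covering, each $\tau_i$ has finite length under the identity component of $\widetilde R_{q_i}$. A symmetric subgroup has an open orbit on the real flag manifold. So each summand is finite-dimensional by \cite[Theorem A]{KO13}.\fin

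\subsection{Non-algebraic groups and the solvable case}\label{nonalg}

Let $G$ now be any connected and simply connected Lie group with an involution, and let $K$ be the identity component of $G^\sigma$. We assume that $\k=[\p,\p]$. Every simply connected symmetric space can be written in this way.

\begin{prop}\label{hull}
There is a connected, simply connected, locally algebraic group $G'$ with an involution extending $\sigma$, such that:
\begin{enumerate}
\item[(i)] $G$ is a closed normal subgroup of $G'$, the quotient $W=G'/G$ is a vector group, and $\k'=\k$;
\item[(ii)] the map $T\mapsto T'=\Ind_G^{G'}T$ identifies $\End_GL^2(G/K)$ with the algebra of those elements of $\End_{G'}L^2(G'/K)$ which commute with multiplication by the unitary characters of $W$;
\item[(iii)] $\langle\kappa_{T'},\varphi\rangle=\langle\kappa_T,\varphi|_\p\rangle$ for $\varphi\in C_c^\infty(\p'_0)$.
\end{enumerate}
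If $G$ is solvable, so is $G'$.
\end{prop}

\pf Take a faithful finite-dimensional representation $\alpha$ of $\g$. In $\alpha\oplus\alpha\sigma$, the involution is conjugation by a matrix. Let $\g'$ be the algebraic hull of $\g$ in this representation. By Chevalley's theorem $[\g',\g']=[\g,\g]$, and this ideal contains $\k$. The inverse image in $\g'$ of the $(-1)$-eigenspace of $\g'/[\g',\g']$ is algebraic and contains $\g$. So it is equal to $\g'$, and $\k'=\k$. The simply connected group $G'$ with Lie algebra $\g'$ satisfies (i).

We have $L^2(G'/K)=\Ind_G^{G'}L^2(G/K)$, so (ii) is the imprimitivity theorem.

Finally, $(T'\phi)(1)=(T(\phi|_G))(1)$. For $Y\in\p'$, the element $\exp Y$ lies in $G$ only if $Y\in\p$. In that case the two Jacobians agree, since $Y$ acts trivially on $\g'/\g$. So $(\EE\varphi)|_G=\EE(\varphi|_\p)$, which gives (iii).\fin

Thus Theorems~\ref{plancherel} and \ref{descent} describe the invariant operators of every simply connected symmetric space. In the solvable case the result has a simple form.

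\begin{theo}\label{solvable}
Let $G/K$ be as above, with $G$ solvable. There is an injective normal $*$-homomorphism
\[
L^\infty(\p^*)^K\longrightarrow\End_GL^2(G/K),\qquad F\mapsto T_F,
\]
such that
\[
\langle\kappa_{T_F},\varphi\rangle=\int_{\p^*}F\,\widehat\varphi\qquad\text{for all }\varphi\in C_c^\infty(\p_0).
\]
In other words, on $\Exp\,\p_0$ the kernel of $T_F$ is $J^{-1/2}$ times the Fourier transform of $F$.
\end{theo}

\pf We represent $F$ by a bounded Borel function which is strictly $K$-invariant.

Suppose first that $G$ is locally algebraic. The image of $R_q$ in the algebraic quotient of $G$ is a reductive subgroup of a connected solvable group, so it is commutative. Hence $\exp\rr^-$ is central in $\widetilde R_q$. Connected subgroups of $G$ are simply connected, so $\exp\rr$ is a vector group. The identity component of $X_q$ is therefore $\rr^-$ itself, and its Jacobian is $1$.

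Let $T_{F,q}$ be the Fourier multiplier by $F_q$ for the action of $\exp\rr^-$ on $\HH_q$. It commutes with $\widetilde R_q$, and
\[
\langle\kappa_{T_{F,q}},\psi\rangle=\int F_q\,\widehat\psi .
\]
The field $(T_{F,q})$ is $K$-equivariant. Let $T_F$ be the operator with these diagonal entries and with no other entries. Then $F\mapsto T_F$ is a normal $*$-homomorphism. The formula for $\kappa_{T_F}$ follows from Theorem~\ref{descent} and Lemma~\ref{invariant}. The homomorphism is injective, because the spectral measure of $\exp\rr^-$ in $\HH_q$ is of Lebesgue class.

In the general case, take $G'$ as in Proposition~\ref{hull}, and let $F'$ be the pull-back of $F$ to $\p'^*$. Let $\xi\in\p'^*$ vanish on $\g$, and let $M_\xi$ be multiplication by the character $e^{-i\xi}$ of $W$.

The form $\xi$ vanishes on $[\g',\g']$. So $f$ and $f+\xi$ have the same chain of groups and the same group $R_q$. Their oscillator representations differ by the character $e^{i\xi}$ of $U_q$. At each step of the first reduction we have $(M_\xi\phi)^\ell=e^{-i\xi}\,\phi^{\ell-\xi}$. At the last step, $M_\xi$ becomes multiplication by $e^{-i\xi}$ on $X_q$, which translates the spectrum of $\exp\rr^-$ by $\xi|_\rr$. So $M_\xi T_{F'}M_\xi^{-1}$ is the operator attached to the translate of $F'$ by $\xi$, and this translate is $F'$.

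By Proposition~\ref{hull}(ii), $T_{F'}$ is induced by a unique operator $T_F$ on $L^2(G/K)$. By (iii),
\[
\langle\kappa_{T_F},\varphi|_\p\rangle=\int_{\p'^*}F'\,\widehat\varphi=\int_{\p^*}F\,\widehat{\varphi|_\p}.
\]
Every element of $C_c^\infty(\p_0)$ is such a restriction.\fin

\noindent{\bf Final remarks:}
\begin{enumerate}
\item By Theorem~\ref{plancherel}, the discrete series of $G/K$ consists of the representations $\pi(q,\tau)$ such that $K\cdot L_q$ has non-empty interior in $\p^*$ and $\tau$ occurs discretely in $\HH_q$.

\item The character $\varepsilon_q$ and the sum over $K$-orbits are both needed. Let $G$ be the semi-direct product of $Sp(V)$ and the Heisenberg group of $V$, and let $K=GL(V^+)\ltimes V^+$. Then $X_q=Sp(V)/GL(V^+)$, the character $\varepsilon_q$ has order $4$, and the spectrum is built from genuine representations of the metaplectic group. For the space of oriented lines in the Euclidean plane, each generic $G$-class contains two $K$-orbits, and the multiplicity is $2$.

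\item Theorems~\ref{plancherel} and \ref{descent} are reductions to the reductive case, on which they say nothing new. They hold for infinite coverings. In that case the groups $\widetilde R_q$ may leave the class treated in \cite{De98,BS05}, and we do not claim an explicit decomposition of $\HH_q$.

\item Lemma~\ref{jacobian} uses the regularity of $\ell$. This is enough for $L^2$ and for differential operators. Our method does not treat the convolution of arbitrary invariant germs, whose Fourier transforms may be carried by singular orbits. For the spaces considered in \cite{Ro86,To02}, the deformation methods of those papers do treat it.
\end{enumerate}

\begin{thebibliography}{Be84b}

\bibitem[Ba87]{Ba87} E.~P. van den Ban, Invariant differential operators on a semisimple symmetric space and finite multiplicities in a Plancherel formula, \emph{Ark. Mat.} 25 (1987), 175--187.

\bibitem[BS05]{BS05} E.~P. van den Ban, H. Schlichtkrull, The Plancherel decomposition for a reductive symmetric space I, II, \emph{Invent. Math.} 161 (2005), 453--566 and 567--628.

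\bibitem[Be84a]{Be84a} Y. Benoist, Analyse harmonique sur les espaces symétriques nilpotents, \emph{J. Funct. Anal.} 59 (1984), 211--253.

\bibitem[Be84b]{Be84b} Y. Benoist, Multiplicité un pour les espaces symétriques exponentiels, \emph{Mém. Soc. Math. France} 15 (1984), 1--37.

\bibitem[Br56]{Br56} F. Bruhat, Sur les représentations induites des groupes de Lie, \emph{Bull. Soc. Math. France} 84 (1956), 97--205.

\bibitem[CT08]{CT08} A.~S. Cattaneo, C. Torossian, Quantification pour les paires symétriques et diagrammes de Kontsevich, \emph{Ann. Sci. Éc. Norm. Supér.} 41 (2008), 789--854.

\bibitem[De98]{De98} P. Delorme, Formule de Plancherel pour les espaces symétriques réductifs, \emph{Ann. of Math.} 147 (1998), 417--452.

\bibitem[DM78]{DM78} J. Dixmier, P. Malliavin, Factorisations de fonctions et de vecteurs indéfiniment différentiables, \emph{Bull. Sci. Math.} 102 (1978), 305--330.

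\bibitem[Du82]{Du82} M. Duflo, Théorie de Mackey pour les groupes de Lie algébriques, \emph{Acta Math.} 149 (1982), 153--213.

\bibitem[Ho95]{Ho95} L. Hörmander, Symplectic classification of quadratic forms, and general Mehler formulas, \emph{Math. Z.} 219 (1995), 413--449.

\bibitem[Kh82]{Kh82} M.~S. Khalgui, Caractères des groupes de Lie, \emph{J. Funct. Anal.} 47 (1982), 64--77.

\bibitem[KO13]{KO13} T. Kobayashi, T. Oshima, Finite multiplicity theorems for induction and restriction, \emph{Adv. Math.} 248 (2013), 921--944.

\bibitem[Li86]{Li86} R.~L. Lipsman, Harmonic analysis on non-semisimple symmetric spaces, \emph{Israel J. Math.} 54 (1986), 335--350.

\bibitem[Li89]{Li89} R.~L. Lipsman, Harmonic analysis on exponential solvable homogeneous spaces: the algebraic or symmetric cases, \emph{Pacific J. Math.} 140 (1989), 117--147.

\bibitem[Li93]{Li93} R.~L. Lipsman, The Plancherel formula for homogeneous spaces with polynomial spectrum, \emph{Pacific J. Math.} 159 (1993), 351--377.

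\bibitem[Ma58]{Ma58} G.~W. Mackey, Unitary representations of group extensions I, \emph{Acta Math.} 99 (1958), 265--311.

\bibitem[Mo56]{Mo56} G.~D. Mostow, Fully reducible subgroups of algebraic groups, \emph{Amer. J. Math.} 78 (1956), 200--221.

\bibitem[Po72]{Po72} N.~S. Poulsen, On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups, \emph{J. Funct. Anal.} 9 (1972), 87--120.

\bibitem[Ro86]{Ro86} F. Rouvière, Espaces symétriques et méthode de Kashiwara-Vergne, \emph{Ann. Sci. École Norm. Sup.} 19 (1986), 553--581.

\bibitem[Ro14]{Ro14} F. Rouvière, \emph{Symmetric Spaces and the Kashiwara-Vergne Method}, Lecture Notes in Math. 2115, Springer, 2014.

\bibitem[To93]{To93} C. Torossian, Opérateurs différentiels invariants sur les espaces symétriques I, II, \emph{J. Funct. Anal.} 117 (1993), 118--214.

\bibitem[To02]{To02} C. Torossian, Méthodes de Kashiwara-Vergne-Rouvière pour certains espaces symétriques, arXiv:math/0202217.

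\end{thebibliography}

\end{document}
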